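\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bO}{\overline{\mathcal{O}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Monotonicity of generalized Hall-Littlewood functions\\ and a conjecture of Lascoux, Leclerc and Thibon}
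\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The functions $H_\mu^\ell$ of Lascoux, Leclerc and Thibon, extended to the classical groups by Lecouvey, run from the Weyl character $s_\mu$ to the Hall-Littlewood function $Q'_\mu$ as the level $\ell$ grows. We study when this interpolation is monotone, coefficient by coefficient in $q$. We prove that in type $A$ it always is, as Lascoux, Leclerc and Thibon conjectured. The same holds in types $D_n$ and $E_6$. In types $B_n$, $C_n$, $F_4$ and $G_2$ we find exactly the levels at which it fails. Some levels in types $E_7$ and $E_8$ are left open. We also extend Lecouvey's branching formula to all root systems and all levels.
\end{abstract}

\section{Introduction}

Let $\mu$ be a partition. For each integer $\ell\geq1$, Lascoux, Leclerc and Thibon \cite{LLT} defined a symmetric function $H_\mu^\ell$ by counting the $\ell$-ribbon tableaux of shape $\ell\mu$ according to their spin. The sequence starts at the Schur function $s_\mu$ and stabilizes at
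\[
Q'_\mu=\sum_\lambda K_{\lambda,\mu}(q)s_\lambda ,
\]
where the $K_{\lambda,\mu}(q)$ are Lusztig's $q$-analogues of the weight multiplicities. Write $F\leq F'$ when the coefficients of $F'-F$ on the $s_\lambda$ belong to $\mathbb N[q]$. Conjecture 6.4 of \cite{LLT} asserts that
\begin{equation}\label{conj}
s_\mu=H^1_\mu\leq H_\mu^2\leq H_\mu^3\leq\cdots\leq Q'_\mu .
\end{equation}
At $q=1$, $H_\mu^\ell$ is the product of the Schur functions $s_{(\mu_i,\mu_{i+\ell},\mu_{i+2\ell},\dots)}$ for $1\leq i\leq\ell$. This specialization of (\ref{conj}) was proved by Lam, Postnikov and Pylyavskyy \cite{LPP} by means of Temperley-Lieb immanants. To our knowledge, (\ref{conj}) itself has remained open.

Leclerc and Thibon \cite{LT} identified the Schur coefficients of $H^\ell_\mu$ with parabolic Kazhdan-Lusztig polynomials, which are nonnegative by \cite{KT}. Lecouvey \cite{Lec} took this description as a definition for the orthogonal and symplectic groups. He showed that the resulting functions again join $s_\mu$ to $Q'_\mu$. He also showed that their coefficients at $q=1$ are branching coefficients to a subgroup of Levi type, provided that $\ell$ is odd in types $C$ and $D$. Grojnowski and Haiman \cite{GH} gave a definition for every reductive group. Lanini and Ram \cite{LR} compared the two definitions and established the link with plethysm in all types and at all levels. Kazhdan-Lusztig positivity does not by itself compare two levels, since different levels involve different parabolic modules.

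\bigskip

This paper makes that comparison. Let $G$ be a simple group with Coxeter number $h$, and define $H^\ell_\mu$ by (\ref{defH}) below. Our main result (Theorems \ref{main} and \ref{exc}) says that, outside types $E_7$ and $E_8$, the property
\begin{equation}\label{mono}
H_\mu^\ell\leq H_\mu^m\quad\text{for every dominant weight $\mu$ and every $m>\ell$}
\end{equation}
holds if and only if $\ell$ does not appear in the following table.
\[
\begin{array}{c|c|c|c|c|c}
\text{type}&A_{n-1},\ D_n,\ E_6&B_n&C_n&F_4&G_2\\ \hline
\text{excluded levels}&\text{none}&\ell\text{ even},\ \ell<2n&\ell\text{ even},\ \ell\leq n&2,3,4,8&2,3
\end{array}
\]
In particular (\ref{conj}) is true, and (\ref{mono}) holds at every odd level for every classical group. In types $E_7$ and $E_8$ we prove (\ref{mono}) for $\ell\leq2$ and for $\ell\geq h/2$, and we do not decide the other levels. In all types, $h$ is the least level at which $H^\ell_\mu=Q'_\mu$ for all $\mu$.

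The first step is a branching formula for the power sum plethysm, valid for every $G$ and every $\ell$ (Theorem \ref{branch}). It removes the restrictions on type and parity from the formula of \cite{Lec}, and its proof is short once \cite{LR} is available. We deduce that, at the levels not excluded above, $H_0^\ell$ specializes at $q=1$ to the character of the ring of functions on a nilpotent orbit closure. The heart of the paper is Theorem \ref{crit}: \emph{this one identity, for $\mu=0$ and $q=1$, implies (\ref{mono}).} To prove it, we realize the coefficients of all the $H^\ell_\mu$ in the twisted cohomology of a nested family of affine spaces in one affine Grassmannian. We then show that the restriction maps to the smallest of these spaces are injective.

Several ingredients come from elsewhere. For $\ell=1$ our sheaves form the Iwahori-Whittaker model of \cite{BGMRR}. For general $\ell$ we use the geometric Steinberg formula \cite{ABBGM,AR} and the derived Satake equivalence \cite{BF}. The role of nilpotent orbits is suggested by the cohomology of small quantum groups, computed by Bendel, Nakano, Parshall and Pillen \cite{BNPP}. The idea of reading the support of a module from its $G$-multiplicities is due to Achar and Vogan (see \cite{AV}).

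\bigskip

Section 2 collects what we need on Kazhdan-Lusztig polynomials and nilpotent orbits. Section 3 contains the computations at $q=1$. In Section 4 we describe the geometric model, and in Section 5 we compare the functions $H_\mu^\ell$. The exceptional root systems are treated in Section 6.

\section{Background}

\subsection{Root systems}

Let $G$ be a simple and simply connected complex group, with Lie algebra $\g$ and maximal torus $T$. We write $R\supset R^+$ for the roots, $P\supset Q$ for the weight and root lattices, $P^+$ for the dominant weights, $W$ for the Weyl group and $\varepsilon$ for its signature. Let $\rho$ and $\rho^\vee$ be the half sums of the positive roots and coroots. The heights are $\hgt\alpha=\langle\alpha,\rho^\vee\rangle$ and $\hgt\alpha^\vee=\langle\rho,\alpha^\vee\rangle$. For $\lambda\in P^+$, the simple module $V(\lambda)$ has character $s_\lambda=\sum_\beta K_{\lambda,\beta}e^\beta$. The plethysm $\psi_\ell$ is the linear map $e^\beta\mapsto e^{\ell\beta}$.

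Fix $\ell\geq1$ and set
\[
x=\rho/\ell,\qquad R_\ell=\{\alpha\in R\mid \hgt\alpha^\vee\in\ell\mathbb Z\},\qquad R_\ell^+=R_\ell\cap R^+ .
\]
Then $R_\ell$ is a root system, which is empty exactly when $\ell\geq h$. Stabilizers in $W\ltimes Q$ are generated by reflections, so the Weyl group of $R_\ell$ is
\begin{equation}\label{Wl}
W_\ell=\{w\in W\mid wx-x\in Q\}.
\end{equation}
Let $P_\ell$ be the set of $\nu\in P$ such that $\langle\nu+x,\alpha^\vee\rangle>0$ for all $\alpha\in R_\ell^+$. For $\nu\in P_\ell$ the weight $\ell\nu+\rho$ is regular. Hence there are unique $w_\nu\in W$ and $\gamma(\nu)\in P^+$ with $w_\nu(\ell\nu+\rho)=\gamma(\nu)+\rho$. Put $d_\nu=\langle\nu,2\rho^\vee\rangle$ and
\begin{equation}\label{D}
D(\nu)=\sum_{\alpha\in R^+}\big\lfloor|\langle\nu+x,\alpha^\vee\rangle|\big\rfloor=\sum_{\alpha\in R^+}\big\lfloor\langle\gamma(\nu)+\rho,\alpha^\vee\rangle/\ell\big\rfloor .
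\end{equation}
Exactly $l(w_\nu)$ of the numbers $y=\langle\nu+x,\alpha^\vee\rangle$ are negative. These are not integers, so they satisfy $\lfloor|y|\rfloor=-\lfloor y\rfloor-1$. Therefore
\begin{equation}\label{par}
D(\nu)\equiv D(0)+d_\nu+l(w_\nu)\pmod 2 .
\end{equation}
Every $\mu\in P^+$ lies in $P_\ell$, with $w_\mu=1$, $\gamma(\mu)=\ell\mu$ and $D(\mu)=D(0)+d_\mu$.

\subsection{The polynomials $K^\ell_{\lambda,\mu}(q)$}

Regard $W\ltimes\ell Q$ as a Coxeter group by means of the antidominant alcove $\mathcal A$ with vertex $0$. For $\beta\in P$, let $w(\beta)$ be the shortest element such that $\beta\in w(\beta)\overline{\mathcal A}$. Take $\beta,\beta'\in P^++\rho$ in the same orbit, and let $W'$ be the stabilizer of the point where this orbit meets $\overline{\mathcal A}$. The parabolic Kazhdan-Lusztig polynomial of the pair is
\[
P^-_{\beta',\beta}(v)=v^{\,l(w(\beta))-l(w(\beta'))}\sum_{z\in W'}(-1)^{l(z)}P_{w(\beta')z,\,w(\beta)}(v^{-2}),
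\]
where the $P_{y,w}$ are the ordinary Kazhdan-Lusztig polynomials (see \cite{So}). Counting separating hyperplanes gives $l(w(\gamma(\nu)+\rho))=D(\nu)+|R^+\setminus R_\ell^+|$. So for $\nu,\nu'\in P_\ell$ congruent modulo $Q$,
\begin{equation}\label{parP}
P^-_{\gamma(\nu')+\rho,\gamma(\nu)+\rho}(v)\in v^{D(\nu)-D(\nu')}\mathbb Z[v^{-2}] .
\end{equation}
For $\lambda,\mu\in P^+$ with $\lambda-\mu\in Q$, the integer $D(\lambda)-D(\mu)$ is even. We may thus define
\begin{equation}\label{defH}
K^\ell_{\lambda,\mu}(v^2)=P^-_{\ell\mu+\rho,\ell\lambda+\rho}(v),\qquad H^\ell_\mu=\sum_{\lambda\in P^+}K^\ell_{\lambda,\mu}(q)\,s_\lambda ,
\end{equation}
with $K^\ell_{\lambda,\mu}=0$ when $\lambda-\mu\notin Q$. The sum is a formal series.

The product theorem of Lanini and Ram \cite[Theorem 1.3]{LR}, applied to $\ell\lambda$ with the Hecke parameter set to $1$, gives for every $\ell\geq1$
\begin{equation}\label{LRf}
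\psi_\ell(s_\lambda)=\sum_\gamma P^-_{\gamma+\rho,\ell\lambda+\rho}(-1)\,s_\gamma .
\end{equation}
Here $\gamma$ runs over the dominant weights such that $\gamma+\rho$ lies in the orbit of $\ell\lambda+\rho$.

\medskip
\noindent\textbf{Remarks:}

\noindent(i) The variable called $q$ in \cite{LT} and \cite{Lec} is our $v$. Let $\mu$ be a partition and $G=SL_n$ with $n\geq|\mu|$. By \cite{LT}, the function of \cite{LLT} is obtained by keeping in (\ref{defH}) the terms indexed by the partitions of $|\mu|$.

\noindent(ii) In \cite{Lec} the sum runs over all partitions $\lambda$. This makes a difference only for even $\ell$ in types $C$ and $D$, where terms with $\lambda-\mu\notin Q$ may appear. Such terms never occur in $Q'_\mu$, so we leave them out. Their values at $q=1$ are covered by Theorem \ref{branch}.

\subsection{Nilpotent orbits}

Let $\cO$ be an orbit in the nilpotent cone $\mathcal N\subset\g$. One has $\C[\cO]=\C[\bO]$ if and only if $\bO$ is normal. Let $\mathsf P$ be a parabolic subgroup with Levi factor $L$ and nilradical $\mathfrak u$, and let $\cO_0$ be a nilpotent $L$-orbit. The image of $G\times_{\mathsf P}(\bO_0+\mathfrak u)\to\g$ is the closure of the \emph{induced} orbit $\cO$. The induction is \emph{birational} if this map is birational onto $\bO$. We use the following known results.

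\begin{itemize}
\item[(N1)] If the induction is birational, then $\C[\cO]\simeq\Ind_L^G\C[\cO_0]$ as $G$-modules (see \cite{McG} and \cite[Chapter 2]{LMM}).

\item[(N2)] In type $A$, all inductions are birational and all orbit closures are normal \cite{KP1}. In $\mathfrak{so}_N$ and $\mathfrak{sp}_N$, an orbit closure is normal when it has no minimal degeneration of type (e) \cite[Theorem 16.2]{KP2}. Such a degeneration requires four consecutive parts $k,k,k',k'$ in the Jordan type, with $k>k'\geq0$ both even for $\mathfrak{so}_N$ and both odd for $\mathfrak{sp}_N$.

\item[(N3)] If $\g$ is simply laced, its largest spherical nilpotent orbit has normal closure. Its ring of functions is the sum of the self-dual modules $V(\lambda)$ with $\lambda\in Q$, each taken once (see the tables in \cite{Co}, and \cite{AHV} for $E_8$). In $\mathfrak{so}_{2c}$, $c\geq2$, this orbit has type $(3,2^{c-2},1)$ for $c$ even and $(3,2^{c-3},1^3)$ for $c$ odd.
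\end{itemize}

The next two lemmas are also known, and we recall the arguments.

\begin{lemma}\label{bir}
Let $\g_N$ denote $\mathfrak{so}_N$ or $\mathfrak{sp}_N$. In the Levi subalgebra $\g_{r_0}\times\prod_{j\geq1}\mathfrak{gl}_{r_j}$, let $\cO_0$ have type $\pi_0$ on the first factor and be zero on the others. If $\pi=\pi_0+\sum_{j\geq1}(2^{r_j})$ is a Jordan type for $\g_N$, then the induced orbit has type $\pi$ and the induction is birational.
\end{lemma}

\begin{proof}
The group $\mathsf P$ stabilizes a self-dual flag in $\C^N$. Induction in $GL_N$ from the stabilizer of this flag gives the type $\pi$, so the type of $\cO$ is at most $\pi$. An orbit of type $\pi$ has codimension $\frac12(\sum_i\pi_i'^{\,2}\mp o(\pi))$ in $\g_N$, where $\pi'$ is the conjugate partition and $o(\pi)$ is the number of odd parts \cite[Section 6.1]{CM}. Since $o(\pi)=o(\pi_0)$, this is the codimension of $\cO_0$ in the Levi subalgebra. Induction preserves codimension, so $\cO$ has type $\pi$. The fibre over a point of $\cO$ then embeds in the corresponding fibre for $GL_N$, which is a point.
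\end{proof}

\begin{lemma}\label{supp}
Two finitely generated $G$-equivariant $\C[\mathcal N]$-modules which are isomorphic as $G$-modules have the same support.
\end{lemma}

\begin{proof}
We use two facts from \cite{Bez} (see also \cite{AV}). First, the Grothendieck group $K^G(\mathcal N)$ is spanned by the direct images of the dominant line bundles on the Springer resolution. Their $G$-characters are those of the modules $\Ind_T^G\beta$, $\beta\in P/W$, which are linearly independent. So our two modules have the same class. Second, for $Y\subset\mathcal N$ closed and $G$-stable, the map $K^G(Y)\to K^G(\mathcal N)$ is injective, because both groups have bases of simple perverse coherent sheaves. Take for $Y$ the union of the two supports. The two modules then have the same length at each generic point of $Y$.
\end{proof}

\section{Plethysm and nilpotent orbits}

\subsection{A branching formula for all types and all levels}

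Let $\g(\ell)$ be the reductive Lie algebra with the same Cartan subalgebra as $\g$ and with root system $R_\ell$. Let $\rho_\ell$ be the half sum of $R^+_\ell$. For $\nu\in P_\ell$, denote by $E(\nu)$ the finite dimensional simple $\g(\ell)$-module of highest weight $\nu+x-\rho_\ell$. Since $s_\lambda$ is $W_\ell$-invariant, $V(\lambda)$ defines a virtual $\g(\ell)$-module. Set
\[
b_{\lambda,\nu}=[V(\lambda)\otimes E(0):E(\nu)] .
\]
Write $a_\beta=\sum_{w\in W}\varepsilon(w)e^{w\beta}$, and let $a^\ell_\beta$ be the same sum taken over $W_\ell$. Weyl's formula for $\g(\ell)$ and (\ref{Wl}) give
\begin{equation}\label{weyl}
s_\lambda a_x^\ell=\sum_{\nu\in P_\ell\cap(\lambda+Q)}b_{\lambda,\nu}\,a^\ell_{\nu+x},\qquad b_{\lambda,\nu}=\sum_{w\in W_\ell}\varepsilon(w)K_{\lambda,\nu+x-wx}.
\end{equation}

\begin{theorem}\label{branch}
For every $G$, every $\ell\geq1$ and every $\lambda\in P^+$,
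\[
\psi_\ell(s_\lambda)=\sum_{\nu\in P_\ell\cap(\lambda+Q)}\varepsilon(w_\nu)\,b_{\lambda,\nu}\,s_{\gamma(\nu)} .
\]
The weights $\gamma(\nu)$ in this sum are distinct, and $b_{\lambda,\nu}=P^-_{\gamma(\nu)+\rho,\ell\lambda+\rho}(1)$. In particular, for $\mu\in P^+$,
\begin{equation}\label{atone}
K^\ell_{\lambda,\mu}(1)=[V(\lambda)\otimes E(0):E(\mu)]=\sum_{w\in W_\ell}\varepsilon(w)K_{\lambda,\mu+x-wx}.
\end{equation}
\end{theorem}

\begin{proof}
Apply $\psi_\ell$ to the first identity in (\ref{weyl}) and antisymmetrize over $W/W_\ell$. This gives $\psi_\ell(s_\lambda)a_\rho=\sum_\nu b_{\lambda,\nu}a_{\ell\nu+\rho}$, which is the stated expansion. If $\gamma(\nu)=\gamma(\nu')$, then $\nu'+x=w(\nu+x)$ for some $w\in W$. As $\nu'-\nu\in Q$, we have $w\in W_\ell$ by (\ref{Wl}), and hence $\nu=\nu'$. Finally, (\ref{par}) and (\ref{parP}) show that $P^-_{\gamma(\nu)+\rho,\ell\lambda+\rho}(-1)=\varepsilon(w_\nu)P^-_{\gamma(\nu)+\rho,\ell\lambda+\rho}(1)$. It remains to compare with (\ref{LRf}).
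\end{proof}

\noindent\textbf{Remarks:}

\noindent(i) If $\ell$ is prime to the lacing number, then $R_\ell$ is closed in $R$, so $\g(\ell)\subset\g$ and $V(\lambda)$ is a genuine $\g(\ell)$-module. When $\g(\ell)$ is a Levi subalgebra and $\dim E(0)=1$, we recover the formula of \cite{Lec}. The factor $E(0)$ is needed in general: for $\mathfrak{so}_8$ and $\ell=2$ one finds $\g(2)=\mathfrak{sl}_2^4$ and $\dim E(0)=2$.

\noindent(ii) The sign of $s_\gamma$ in $\psi_\ell(s_\lambda)$ depends only on $\gamma$ and on the class of $\lambda$ modulo $Q$. This accounts for the alternating signs noticed in \cite{Lec} for $Sp_{2n}$ and $\ell$ even.

\noindent(iii) The algebra $\g(\ell)$ and the module $E(0)$ appear in the work of Nadimpalli, Pattanayak and Prasad \cite{NPP} on character values at torsion elements.

\subsection{Orbital levels}\label{orbsec}

We call the level $\ell$ \emph{orbital} if there is a nilpotent orbit $\cO$ such that
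\[
[\C[\bO]:V(\lambda)]=K^\ell_{\lambda,0}(1)\quad\text{for all }\lambda\in P^+ .
\]
For $\lambda\in Q$ the right-hand side is the coefficient of $s_0$ in $\psi_\ell(s_\lambda)$, so it is the same for $V(\lambda)$ and its dual. Level $1$ is orbital with $\cO=0$. Every $\ell\geq h$ is orbital with $\bO=\mathcal N$, by Kostant's theorem. For $\ell=2$ the coefficient is the Frobenius-Schur indicator, which for $\lambda\in Q$ equals $1$ if $V(\lambda)$ is self-dual and $0$ otherwise. So (N3) says that level $2$ is orbital in simply laced types.

For other levels we use induction of orbits. Let $L\supset T$ be a Levi subgroup whose root system contains $R_\ell$. For an $L$-module $E$, put $\kappa(E)=\sum_{w\in W_\ell}\varepsilon(w)\dim E_{x-wx}$. Then $K^\ell_{\lambda,0}(1)=\kappa(V(\lambda))$ by (\ref{atone}). Frobenius reciprocity and (N1) yield:

\begin{lemma}\label{levi}
Suppose that $\kappa(E)=[\C[\cO_0]:E]$ for all simple $L$-modules $E$, where $\cO_0$ is a nilpotent $L$-orbit. If $\cO_0$ induces birationally to an orbit with normal closure, then $\ell$ is orbital.
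\end{lemma}

By Weyl's formula, the first hypothesis holds with $\cO_0=0$ under the condition
\begin{equation}\label{star}
\text{$R_\ell$ is the root system of $L$, and its simple coroots have height $\ell$.}
\end{equation}
We now assume $1<\ell<h$ and go through the classical groups. In the usual basis $e_1,\dots,e_n$, we take $\rho_i=i-\frac12$, $i$ and $i-1$ in types $B_n$, $C_n$ and $D_n$ respectively.

\subsubsection{The case of $SL_n$}

Here $R_\ell=\{e_j-e_i\mid i\neq j,\ i\equiv j \bmod\ell\}$, so (\ref{star}) holds. By (N2), every level is orbital.

\subsubsection{The case of $SO_N$ with $\ell$ odd}

Consider the list of $N$ integers
\[
0,\pm1,\pm3,\dots,\pm(2n-1)\ \text{ if }N=2n+1,\qquad 0,0,\pm1,\dots,\pm(n-1)\ \text{ if }N=2n .
\]
Let $r_j$ be the number of its entries congruent to $j$ modulo $\ell$. Then $R_\ell$ is the root system of the Levi subalgebra $\mathfrak{so}_{r_0}\times\prod_{0<j<\ell/2}\mathfrak{gl}_{r_j}$. On the first factor, $x$ is the half sum of the positive roots. On each of the others its coordinates form, after sign changes, a progression of step $1$. So (\ref{star}) holds.

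Write $N-1=k\ell+b$ with $0\leq b<\ell$, and remove one $0$ from the list. What remains is a symmetric arithmetic progression, in which $b$ residues occur $k+1$ times and the others $k$ times. By symmetry, the residue $0$ is among the former exactly when $b$ is odd. The partition with column lengths $r_0,\dots,r_{\ell-1}$ is therefore
\[
\pi=(\ell^k,b+1)\ \text{ for $b$ even},\qquad \pi=(\ell^k,b,1)\ \text{ for $b$ odd}.
\]
All its parts are odd. By Lemma \ref{bir} with $\pi_0=(1^{r_0})$ and by (N2), $\ell$ is orbital.

\subsubsection{The case of $Sp_{2n}$}

For $\ell$ odd we argue in the same way with the list $\pm1,\dots,\pm n$ and the factor $\mathfrak{sp}_{r_0}$. This time one $0$ must be added to obtain a progression. With $2n+1=k\ell+b$ and $0\le b<\ell$ we find
\[
\pi=(\ell^k,b-1)\ \text{ for $b$ odd ($k$ even)},\qquad\pi=(\ell^{k-1},\ell-1,b)\ \text{ for $b$ even ($k$ odd)}.
\]
For $\ell$ even and $\ell>n$, we have $R_\ell^+=\{e_i+e_j\mid i<j,\ i+j=\ell\}$. Then (\ref{star}) holds with $L=GL_2^{\,n-\ell/2}\times GL_1^{\,\ell-n}$, and $\pi=(\ell,2n-\ell)$. Each of these partitions is symplectic and has at most one distinct odd part. By Lemma \ref{bir} and (N2), these levels are orbital.

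\subsubsection{The case of $SO_{2n}$ with $\ell$ even}

Let $c\geq2$ be the number of multiples of $\ell/2$ among $0,\dots,n-1$. For $0<j<\ell/2$, let $r_j$ be the number of integers congruent to $j$ modulo $\ell$ in $[1-n,n-1]$. Since $(c-1)\ell/2\leq n-1<c\ell/2$, each $r_j$ equals $c-1$ or $c$. Let $s$ be the number of $j$ with $r_j=c$.

The roots of the Levi subalgebra $\mathfrak{so}_{2c}\times\prod_j\mathfrak{gl}_{r_j}$ contain $R_\ell$. On each $\mathfrak{gl}_{r_j}$ the situation is as before. On $\mathfrak{so}_{2c}$, the weight $x$ becomes $\frac12(0,1,\dots,c-1)$, which is the weight attached to level $2$ for this algebra. By (N3), the first hypothesis of Lemma \ref{levi} holds when $\cO_0$ is the largest spherical orbit of $\mathfrak{so}_{2c}$. The partition in Lemma \ref{bir} is
\[
\pi=(\ell+1,\ell^{c-2},2s+1)\ \text{ for $c$ even},\qquad\pi=(\ell+1,\ell^{c-3},\ell-1,2s+1,1)\ \text{ for $c$ odd}.
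\]
Its even parts all equal $\ell$, are even in number, and are followed by an odd part. So Lemma \ref{bir} and (N2) apply. We have proved the following.

\begin{theorem}\label{orb}
Every level is orbital in types $A_{n-1}$ and $D_n$. In type $B_n$, $\ell$ is orbital if it is odd or $\ell\geq2n$. In type $C_n$, $\ell$ is orbital if it is odd or $\ell>n$.
\end{theorem}

\begin{example}
For $SO_{10}$ and $\ell=2,\dots,8$, the orbits have types $(3,2^2,1^3)$, $(3^3,1)$, $(5,3,1^2)$, $(5^2)$, $(7,3)$, $(7,3)$ and $(9,1)$.
\end{example}

\section{Whittaker sheaves and Kazhdan-Lusztig polynomials}

\subsection{The affine Grassmannian}

Let $\check G$ be the adjoint group with root system $R^\vee$ over $\overline{\mathbb F}_p$, for a large prime $p$. Fix a Borel subgroup $\check B=\check T\check U$. The cocharacter lattice of $\check T$ is $P$, so each $\nu\in P$ gives a point $t^\nu$ of $\Gr=\check G((t))/\check G[[t]]$. For $a\in R^\vee$ and $k\in\mathbb Z$, let $U_{a,k}=\{u_a(ct^k)\}$ be the affine root subgroup. It fixes $t^\nu$ if and only if $k\geq\langle\nu,a\rangle$.

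We use \'etale sheaves with coefficients in $\overline{\mathbb Q}_{p'}\simeq\C$, where $p'\neq p$. Let $\cD$ be the bounded constructible derived category of $\Gr$, and write $\Hom^i(A,B)=\Hom_{\cD}(A,B[i])$. The $\check G[[t]]$-equivariant derived category $\cD^{\rm eq}$ acts on $\cD$ on the right by convolution. Let $\cS$ be the geometric Satake functor \cite{MV}. The sheaf $\IC_\lambda=\cS(V(\lambda))$ is the intersection complex of the closure of $\Gr^\lambda=\check G[[t]]t^\lambda$, and $\delta=\IC_0$ is the unit. Since $\cS$ is monoidal,
\begin{equation}\label{rig}
\Hom^\bullet(A*\cS(V),B)=\Hom^\bullet(A,B*\cS(V^*)) .
\end{equation}

Let $I_\ell$ be the pro-unipotent radical of the Iwahori subgroup attached to the alcove containing $(1+\eta)x$, for small $\eta>0$. For a positive coroot $a$,
\begin{equation}\label{Il}
U_{a,k}\subset I_\ell\iff k\geq-\hgt(a)/\ell,\qquad U_{-a,k}\subset I_\ell\iff k>\hgt(a)/\ell .
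\end{equation}
The simple affine roots of this alcove which vanish at $x$ are the pairs $(a,-\hgt(a)/\ell)$, where $a$ is a simple coroot of $R_\ell$. Each gives a homomorphism $\chi_a:I_\ell\to\mathbb G_a$. Put $\chi_\ell=\sum_a\chi_a$, and fix an Artin-Schreier sheaf $\mathrm{AS}$ on $\mathbb G_a$. The $(I_\ell,\chi_\ell^*\mathrm{AS})$-equivariant complexes form a full triangulated subcategory $\cD_\ell\subset\cD$, stable under convolution.

The $I_\ell$-orbits are the affine spaces $X_\ell(\nu)=I_\ell t^\nu$. The character $\chi_\ell$ is trivial on the stabilizer of $t^\nu$ exactly when $\nu\in P_\ell$. In that case $\dim X_\ell(\nu)=D(\nu)$ by (\ref{Il}), and $\chi_\ell^*\mathrm{AS}$ descends to a local system $\cL_\ell$ on the orbit. On the other orbits, every object of $\cD_\ell$ has zero stalks and costalks. For $\nu\in P_\ell$, let $\Delta_\nu$, $\nabla_\nu$ and $\IC^\ell_\nu$ be the $!$-extension, the $*$-extension and the intermediate extension of $\cL_\ell[D(\nu)]$.

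We need two known results about $\cD_\ell$.

\begin{itemize}
\item[(W1)] For $\nu,\nu'\in P_\ell$ congruent modulo $Q$,
\[
\sum_i\dim\Hom^i(\Delta_{\nu'},\IC^\ell_\nu)\,v^i=\sum_i\dim\Hom^i(\IC^\ell_\nu,\nabla_{\nu'})\,v^i=P^-_{\gamma(\nu')+\rho,\gamma(\nu)+\rho}(v).
\]
\item[(W2)] For $\lambda\in P^+$, the complex $\IC_0^\ell*\IC_\lambda$ is a simple perverse sheaf.
\end{itemize}

To match the references, take the alcove containing $(1-\eta)x$ as the fundamental one. Then $\cD_\ell$ is the Whittaker category of \cite[Section 3]{AR} for the set of walls through $x$. The orbit $X_\ell(\nu)$ is labelled by the relative position of $x$ and the vertex $-\nu$, which is that of $(\gamma(\nu)+\rho)/\ell$ and $0$. After pull-back to the affine flag variety, (W1) says that the simple Whittaker sheaves give the Kazhdan-Lusztig basis of the antispherical module; see \cite[Section 4.4]{BY} and \cite[Chapter 11]{RW}.

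Assertion (W2) is the geometric Steinberg formula. It applies because our fundamental alcove is restricted: every simple coroot takes a value in $(0,1)$ at $(1-\eta)x$. For Iwahori-equivariant sheaves with coefficients of characteristic zero it is proved in \cite{ABBGM}. The Whittaker form follows by averaging, which commutes with convolution and sends a simple object to a simple object or to zero \cite{BY,AR}.

\subsection{A nested family of cells}

For $\mu\in P^+$, let $Z(\mu)=\check U[[t]]t^\mu$. This is an affine space of dimension $d_\mu$, open in $\Gr^\mu$.

\begin{lemma}\label{nest}
Let $\mu\in P^+$ and $m>\ell$.
\begin{enumerate}
\item There are closed embeddings $Z(\mu)\subset X_m(\mu)\subset X_\ell(\mu)$, and $\chi_\ell$ vanishes on $X_m(\mu)$. If $\ell\geq h$, then $X_\ell(\mu)=Z(\mu)$.
\item $X_\ell(\mu)\cap\overline{\Gr^\mu}=Z(\mu)$.
\item $\Delta_0=\IC_0^\ell=\nabla_0$.
\end{enumerate}
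\end{lemma}

\begin{proof}
By (\ref{Il}), the negative root subgroups in $I_\ell$ fix $t^\mu$. The Iwahori decomposition then shows that $X_\ell(\mu)$ is an orbit of $U_\ell=I_\ell\cap\check U((t))$. We have $\check U[[t]]\subset U_m\subset U_\ell$, with equalities if $\ell\geq h$. None of the groups $U_{a,-\hgt(a)/\ell}$ with $a>0$ lies in $U_m$, so $\chi_\ell$ vanishes on $U_m$. Orbits of a unipotent group on an affine variety are closed, which gives 1. Assertion 2 follows from $\check U((t))t^\mu\cap\overline{\Gr^\mu}=Z(\mu)$; see \cite[Section 3]{MV}. Finally, (\ref{D}) shows that $D(\nu)\geq D(0)$ for all $\nu\in P_\ell$. So no orbit indexed by $P_\ell$ lies in the boundary of $X_\ell(0)$, which gives 3.
\end{proof}

Put $A_\mu=\Delta_\mu[-D(0)]$, the extension by zero of $\cL_\ell[d_\mu]$. Let $B_\mu$ be the extension by zero of the shifted constant sheaf $\C[d_\mu]$ on $Z(\mu)$. Restriction to $Z(\mu)$ is a morphism $u_\mu:A_\mu\to B_\mu$. We write $u=u_0:A_0\to\delta$. The argument rests on the maps
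\[
u_\mu^*:\Hom^\bullet(B_\mu,\IC_\lambda)\longrightarrow\Hom^\bullet(A_\mu,\IC_\lambda).
\]
By Verdier duality,
\begin{equation}\label{verdier}
\Hom^i(A_\mu,\IC_\lambda)^*=H_c^{d_\mu-i}(X_\ell(\mu),\cL_\ell\otimes\IC_\lambda),
\end{equation}
and $u_\mu^*$ is the transpose of the restriction map to $H_c^\bullet(Z(\mu),\IC_\lambda)$. By Lemma \ref{nest}(2),
\begin{equation}\label{diag}
u_\mu^*:\Hom^0(B_\mu,\IC_\mu)\to\Hom^0(A_\mu,\IC_\mu)\ \text{ is an isomorphism of lines.}
\end{equation}

\begin{lemma}\label{univ}
For $A\in\cD_\ell$ and any finite dimensional $G$-module $V$, composition with $u*\id$ is an isomorphism $\Hom^\bullet(A,A_0*\cS(V))\to\Hom^\bullet(A,\cS(V))$.
\end{lemma}

\begin{proof}
By (\ref{rig}) we may replace $A$ by $A*\cS(V^*)$ and assume that $V$ is trivial. Let $j$ be the inclusion of $X_\ell(0)$. Lemma \ref{nest}(3) gives $A_0=j_*\cL_\ell$. Our map is thus the map $\Hom^\bullet(j^*A,\cL_\ell)\to\Hom^\bullet(A_{t^0},\C)$ which takes the stalk at $t^0$. It is bijective, because $j^*A$ is a sum of shifts of $\cL_\ell$ and $X_\ell(0)$ is an affine space.
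\end{proof}

\begin{proposition}\label{model}
For $\lambda,\mu\in P^+$ we have $A_0*\IC_\lambda\simeq\IC_\lambda^\ell[-D(0)]$ and
\[
\sum_i\dim\Hom^i(A_\mu,\IC_\lambda)\,v^i=K^\ell_{\lambda,\mu}(v^2).
\]
\end{proposition}

\begin{proof}
Lemma \ref{univ} gives $\Hom^\bullet(A_\mu,\IC_\lambda)=\Hom^\bullet(\Delta_\mu,\IC_0^\ell*\IC_\lambda)$. By (W2) and (\ref{diag}), $\IC_0^\ell*\IC_\lambda$ is a simple quotient of $\Delta_\lambda$, so it is $\IC^\ell_\lambda$. The formula follows from (W1) when $\lambda-\mu\in Q$. Otherwise the two sheaves live on different components of $\Gr$, and both sides vanish.
\end{proof}

\begin{corollary}\label{ends}
We have $H^1_\mu=s_\mu$. Moreover, $H^\ell_\mu=Q'_\mu$ for all $\mu$ if and only if $\ell\geq h$.
\end{corollary}

\begin{proof}
The polynomials $K^1_{\lambda,\mu}$ have nonnegative coefficients, $K^1_{\mu,\mu}=1$, and $K^1_{\lambda,\mu}(1)=0$ for $\lambda\neq\mu$ by (\ref{atone}). This gives the first claim. If $\ell\geq h$, then $A_\mu=B_\mu$. So $K^\ell_{\lambda,\mu}$ records the stalk of $\IC_\lambda$ at $t^\mu$, and equals $K_{\lambda,\mu}(q)$ by \cite{Lu}. If $\ell<h$, then $W_\ell\neq1$. Choose $\mu$ so that all the weights $\mu+x-wx$, $w\in W_\ell$, are dominant. At $q=1$ we get $H^\ell_\mu=\sum_w\varepsilon(w)Q'_{\mu+x-wx}$, and this differs from $Q'_\mu$ by linear independence.
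\end{proof}

\subsection{Deformation of the character}

\begin{proposition}\label{rank}
Let $m>\ell$. The rank of $u_\mu^*:\Hom^{2i}(B_\mu,\IC_\lambda)\to\Hom^{2i}(A_\mu,\IC_\lambda)$ is at most the coefficient of $q^i$ in $K^m_{\lambda,\mu}(q)$.
\end{proposition}

\begin{proof}
Put $X=X_m(\mu)$, $Z=Z(\mu)$ and $k=d_\mu-2i$. By Lemma \ref{nest}(1), the transpose of $u_\mu^*$ factors as
\[
H_c^k(X_\ell(\mu),\cL_\ell\otimes\IC_\lambda)\to H_c^k(X,\IC_\lambda)\to H_c^k(Z,\IC_\lambda).
\]
By Proposition \ref{model} and (\ref{verdier}) at level $m$, it is enough to show that the image of the second arrow lies in the image of $H_c^k(X,\cL_m\otimes\IC_\lambda)$.

Each summand $\chi_a$ of $\chi_m$ descends to a function on $X$ which vanishes on $Z$. Define $F:\mathbb A^1\times X\to\mathbb A^1$ and a sheaf $\mathcal H$ on $\mathbb A^1$ by
\[
F(z,y)=\sum_a z^{\hgt(a)}\chi_a(y),\qquad\mathcal H=R^k\mathrm{pr}_{1!}(F^*\mathrm{AS}\otimes\mathrm{pr}_2^*\IC_\lambda).
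\]
Its stalks at $0$ and $1$ are $H_c^k(X,\IC_\lambda)$ and $H_c^k(X,\cL_m\otimes\IC_\lambda)$. Since $F$ vanishes on $\mathbb A^1\times Z$, restriction gives a morphism from $\mathcal H$ to the constant sheaf with fibre $H_c^k(Z,\IC_\lambda)$.

For $z\neq0$ we have $F(z,y)=F(1,\rho(z)y)$, where $\rho$ is viewed as a cocharacter of $\check T$. As $\IC_\lambda$ is $\check T$-equivariant, $\mathcal H$ is constant on $\mathbb G_m$. The extension by zero of a constant sheaf on $\mathbb G_m$ has no cohomology on $\mathbb A^1$. Hence every element of $\mathcal H_0$ extends to a global section of $\mathcal H$. The values of this section at $0$ and at $1$ have the same image in $H_c^k(Z,\IC_\lambda)$.
\end{proof}

\section{Comparison of the functions $H_\mu^\ell$}

By Propositions \ref{model} and \ref{rank}, property (\ref{mono}) holds as soon as all the maps $u_\mu^*$ are onto. We prove this for orbital levels, first when $\mu=0$.

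\subsection{The weight zero}

Let $S=\C[\g]$, with generators in degree $2$. The derived Satake equivalence \cite[Theorem 5]{BF} is a monoidal equivalence between $\cD^{\rm eq}$ and the category of perfect $G$-equivariant dg-modules over $S$. It sends $\cS(V)$ to $S\otimes V$. It is stated for the complex affine Grassmannian, and passes to large characteristic by the usual comparison.

The forgetful functor $\cD^{\rm eq}\to\cD$ has a left adjoint. Indeed, on a $\check G[[t]]$-stable closed subvariety it is pull-back along a smooth map to a quotient stack. Apply this adjoint to $A_0$, take the $S$-dual of the corresponding perfect dg-module, and let $M$ be its cohomology. Then $M$ is a \emph{finitely generated} graded $G$-equivariant $S$-module, and
\begin{equation}\label{M}
\Hom^\bullet(A_0,\cS(V))=(M\otimes V)^G ,
\end{equation}
functorially in the free module $S\otimes V$. Explicitly, an element $\phi\in(S\otimes V)^G$ is an equivariant graded morphism $\delta\to\cS(V)$. Its product with $r\in(M\otimes V')^G$ is the element $(\phi*\id)\circ r$ of $(M\otimes V\otimes V')^G$. Note that $M^G=\Hom^\bullet(A_0,\delta)=\C u$.

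\begin{lemma}\label{ann}
The annihilator $J\subset S$ of $u$ annihilates $M$.
\end{lemma}

\begin{proof}
Let $\phi\in(J\otimes V)^G$, so that $\phi\circ u=0$, and let $r\in(M\otimes V')^G$. By Lemma \ref{univ}, $r=(u*\id)\circ r'$ for some $r'$. Therefore
\[
(\phi*\id)\circ r=((\phi\circ u)*\id)\circ r'=0 .
\]
As $V$ and $V'$ vary, the coordinates of such elements $\phi$ and $r$ span $J$ and $M$.
\end{proof}

\begin{proposition}\label{zero}
Suppose that $\ell$ is orbital, with orbit $\cO$. Then $M=Su\simeq\C[\bO]$, and the map $u^*:\Hom^\bullet(\delta,\cS(V))\to\Hom^\bullet(A_0,\cS(V))$ is onto for every $V$.
\end{proposition}

\begin{proof}
Since $M^G=\C u$, the invariants of positive degree belong to $J$. By Lemma \ref{ann}, $M$ is a $\C[\mathcal N]$-module whose support is the zero set of $J$. By (\ref{M}), Proposition \ref{model} and the hypothesis, $M\simeq\C[\bO]$ as $G$-modules. Lemma \ref{supp} now shows that the zero set of $J$ is $\bO$. We obtain $G$-maps
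\[
\C[\bO]\twoheadleftarrow S/J\hookrightarrow M .
\]
The outer terms have the same finite multiplicities, so both maps are bijective. Hence every element of $(M\otimes V)^G$ has the form $\phi\circ u$.
\end{proof}

\subsection{Arbitrary dominant weights}

\begin{theorem}\label{crit}
Let $G$ be of any type and let $\ell$ be orbital. Then $H^\ell_\mu\leq H^m_\mu$ for all $\mu\in P^+$ and all $m>\ell$.
\end{theorem}

\begin{proof}
Let $\lambda\in P^+\cap(\mu+Q)$. We show that $u_\mu^*$ is onto. By Proposition \ref{model}, a shift of the canonical map $\Delta_\mu\to\IC^\ell_\mu$ is a morphism $g:A_\mu\to A_0*\IC_\mu$. Consider
\begin{equation}\label{two}
\Hom^\bullet(\IC_\mu,\IC_\lambda)\xrightarrow{(u*\id)^*}\Hom^\bullet(A_0*\IC_\mu,\IC_\lambda)\xrightarrow{\ g^*\ }\Hom^\bullet(A_\mu,\IC_\lambda).
\end{equation}
By (\ref{rig}), the first arrow is the map $u^*$ for $V=V(\lambda)\otimes V(\mu)^*$. It is onto by Proposition \ref{zero}.

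By Lemma \ref{univ} and Proposition \ref{model}, the second arrow is the natural map
\[
\Hom^\bullet(\IC^\ell_\mu,\IC^\ell_\lambda)\to\Hom^\bullet(\Delta_\mu,\IC^\ell_\lambda).
\]
It is onto by the usual parity argument, as follows. Let $C$ be the cone of $\Delta_\mu\to\IC_\mu^\ell$, that is, the restriction of $\IC^\ell_\mu$ to the boundary of $X_\ell(\mu)$. By (W1) and (\ref{parP}), $C$ is an iterated extension of objects $\Delta_\nu[k]$ with $k\equiv D(\mu)-D(\nu)$ modulo $2$. For the same reason, $\Hom^i(\Delta_\nu[k],\IC^\ell_\lambda)$ vanishes unless $i-k\equiv D(\lambda)-D(\nu)$. Since $D(\lambda)\equiv D(\mu)$, both $\Hom^\bullet(C,\IC_\lambda^\ell)$ and $\Hom^\bullet(\Delta_\mu,\IC^\ell_\lambda)$ are concentrated in even degrees. The connecting map between them is therefore zero.

So the composite (\ref{two}) is onto. It is composition with $f=(u*\id)\circ g:A_\mu\to\IC_\mu$. By (\ref{diag}), $f$ factors through $u_\mu$. Hence $u_\mu^*$ is onto, and its rank in degree $2i$ is the coefficient of $q^i$ in $K^\ell_{\lambda,\mu}(q)$. Proposition \ref{rank} completes the proof.
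\end{proof}

\subsection{The dominant short root}

All the failures of (\ref{mono}) in our table are detected by one coefficient. Let $\theta$ be the dominant short root, and let $R^+_s$ be the set of short positive roots.

\begin{proposition}\label{short}
For every $\ell\geq1$,
\[
K^\ell_{\theta,0}(q)=\sum_{\substack{\alpha\in R_s^+\\ \hgt\alpha^\vee<\ell}}q^{\hgt\alpha}\ -\sum_{\substack{\alpha\in R_s^+\\ 1<\hgt\alpha^\vee\leq\ell}}q^{\hgt\alpha-1}.
\]
\end{proposition}

\begin{proof}
We have $\overline{\Gr^\theta}=\Gr^\theta\sqcup\{t^0\}$. The kernel of $\check G[t^{-1}]\to\check G$ acts freely on the orbit of $t^0$. This orbit meets $\Gr^\theta$ in the points $\exp(t^{-1}y)t^0$, where $y$ runs over the minimal nilpotent orbit of $\check G$ \cite[Section 2]{MOV}. By (\ref{Il}), such a point lies in $X_\ell(0)$ exactly when $y$ involves only root spaces of height at least $\ell$. The value of $\chi_\ell$ is then the sum of the coordinates of $y$ in height $\ell$.

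The minimal orbit is the union of the $\check B$-orbits of the long root vectors. Hence $X_\ell(0)\cap\Gr^\theta$ is stratified by pieces
\[
Y_\alpha\simeq\mathbb G_m\times\mathbb A^{k(\alpha)},\qquad k(\alpha)=\hgt\theta-\hgt\alpha\qquad(\alpha\in R_s^+,\ \hgt\alpha^\vee\geq\ell).
\]
Here the first factor is the coordinate on the root space of $\alpha^\vee$, and the second is a Schubert cell. On $Y_\alpha$, the function $\chi_\ell$ is the first coordinate if $\hgt\alpha^\vee=\ell$, and is zero otherwise.

Take coefficients in $\cL_\ell\otimes\IC_\theta[-2\hgt\theta]$, which restricts to $\cL_\ell$ on each $Y_\alpha$. Then $H_c^\bullet(Y_\alpha)$ consists of a line in degree $2k(\alpha)+1$ and, if $\hgt\alpha^\vee>\ell$, a line in degree $2k(\alpha)+2$. The stalk at $t^0$ is even and pure, and is described by $K_{\theta,0}(q)$. On every stratum, the cohomology in degrees $2k$ and $2k+1$ has Frobenius weight $2k$. The total cohomology is even by Proposition \ref{model}. So its dimension in degree $2k$ is the sum over the strata of $\dim H_c^{2k}-\dim H_c^{2k+1}$. By (\ref{verdier}), degree $2k$ corresponds to $q^{\hgt\theta-k}$. We obtain
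\[
K^\ell_{\theta,0}(q)=K_{\theta,0}(q)+\sum_{\hgt\alpha^\vee>\ell}q^{\hgt\alpha-1}-\sum_{\hgt\alpha^\vee\geq\ell}q^{\hgt\alpha},
\]
with sums over $R_s^+$. Now subtract the same identity for $\ell=1$, where $K^1_{\theta,0}=0$.
\end{proof}

\subsection{The classical groups}

\begin{theorem}\label{main}
Let $G$ be of classical type and let $1\leq\ell<m$. Then $H^\ell_\mu\leq H^m_\mu$ for all $\mu\in P^+$, except in the following two cases:
\begin{itemize}
\item $G$ has type $B_n$, $\ell$ is even and $\ell<2n$;
\item $G$ has type $C_n$, $\ell$ is even and $\ell\leq n$.
\end{itemize}
In these cases the inequality fails for $\mu=0$, whatever the value of $m$.
\end{theorem}

\begin{proof}
The inequalities follow from Theorems \ref{orb} and \ref{crit}. For the exceptions we use Proposition \ref{short}.

In type $B_n$, the short root $e_i$ has height $i$ and its coroot has height $2i-1$. So $K^m_{\theta,0}(q)$ equals $0$ for odd $m<2n$, $q^{m/2}$ for even $m<2n$, and $q^n$ for $m\geq2n$. The monomial $q^{\ell/2}$ thus occurs at level $\ell$ and at no higher level.

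In type $C_n$, for $i<j$, the pair $(\hgt\alpha,\hgt\alpha^\vee)$ equals $(j-i,j-i)$ for $\alpha=e_j-e_i$ and $(i+j-1,i+j)$ for $\alpha=e_j+e_i$. Consider the coefficient of $q^{\ell-1}$. At every level at least $\ell$, the roots $e_j-e_i$ contribute $(n-\ell+1)-(n-\ell)=1$. The roots $e_j+e_i$ contribute $0$ at level $\ell$, and $(\ell/2-1)-\ell/2=-1$ at every higher level. So the coefficient drops from $1$ to $0$.
\end{proof}

\begin{corollary}
The conjecture (\ref{conj}) of Lascoux, Leclerc and Thibon is true. In type $D_n$ one has likewise $s_\mu=H_\mu^1\leq H_\mu^2\leq\cdots\leq H_\mu^{2n-2}=Q'_\mu$.
\end{corollary}

\begin{example}
For $SO_5$, the module $V(\theta)$ is the vector representation. Its coefficients in $H_0^1$, $H_0^2$, $H_0^3$ and $H_0^4=Q_0'$ are $0$, $q$, $0$ and $q^2$.
\end{example}

\section{Further results and remarks}

\subsection{The exceptional groups}

\begin{theorem}\label{exc}
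Property (\ref{mono}) holds for every $\ell$ in type $E_6$, and for $\ell\leq2$ and $\ell\geq h/2$ in types $E_7$ and $E_8$. In type $F_4$ it holds if and only if $\ell\notin\{2,3,4,8\}$. In type $G_2$ it holds if and only if $\ell\notin\{2,3\}$.
\end{theorem}

\begin{proof}
We begin with the failures. The pairs $(\hgt\alpha,\hgt\alpha^\vee)$ for $\alpha\in R^+_s$ are $(1,1),(2,4),(3,5)$ in type $G_2$, and
\[
(1,1),(1,1),(2,2),(2,3),(3,4),(3,5),(4,5),(4,6),(5,7),(6,9),(7,10),(8,11)
\]
in type $F_4$. In type $G_2$, Proposition \ref{short} gives $K^2_{\theta,0}=K^3_{\theta,0}=q$, whereas $K_{\theta,0}(q)=q^3$. In type $F_4$ it gives $q$, $q^2$, $q^2$ and $q^4+q^5$ for $\ell=2,3,4,8$, whereas $K_{\theta,0}(q)=q^4+q^8$. So $H_0^\ell\not\leq Q'_0$ at these levels.

By Theorem \ref{crit}, it remains to check that the other levels in the statement are orbital. This was seen in \ref{orbsec} for $\ell=1$, for $\ell\geq h$, and for $\ell=2$ in type $E$.

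Suppose that the positive roots of a Levi subgroup are short and pairwise orthogonal, all roots being called short in type $E$. By a theorem of Broer \cite{Br1}, its zero orbit induces birationally to an orbit with normal closure. With Lemma \ref{levi}, this covers $\ell=4,5$ in type $G_2$ and $\ell=9,10,11$ in type $F_4$, where $R^+_\ell$ is a single short root.

It also covers $h/2\leq\ell<h$ in type $E$. There $R_\ell^+$ consists of the roots of height $\ell$. These are orthogonal, because their sums and differences are not roots. A root in their span has coordinates in $\frac12\mathbb Z$ whose squares add up to $1$. The sum of these coordinates is an integer, so the root lies in $R_\ell$. Thus (\ref{star}) holds.

In the following cases, the list of coroots of height divisible by $\ell$ shows that (\ref{star}) holds. A tilde marks short roots, and $\cO$ is induced from the zero orbit.
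\[
\begin{array}{c|c|c|c|c}
&F_4,\ \ell=5&F_4,\ \ell=6,7&E_6,\ \ell=4&E_6,\ \ell=5\\ \hline
R_\ell&\widetilde A_2+A_1&\widetilde A_1+A_1&2A_2+A_1&A_2+2A_1\\
\cO&F_4(a_3)&F_4(a_2)&D_4(a_1)&A_4+A_1
\end{array}
\]
The first three orbits are even, with $L$ as their Jacobson-Morozov Levi subgroup, and the last one is simply connected \cite[Chapter 8]{CM}. So the inductions are birational. The closures are normal by \cite{Br2} and \cite{Som}, and Lemma \ref{levi} applies.

The last case is $\ell=3$ in type $E_6$. Let $J_x$ be the maximal ideal of $U(\g)$ with infinitesimal character $x$. Since $x$ is dominant and regular, the Verma module $M(x-\rho)$ is projective, and its simple quotient $L(x-\rho)$ has character $\sum_{w\in W_\ell}\varepsilon(w)\operatorname{ch}M(wx-\rho)$. Moreover $U(\g)/J_x$ is the space of $G$-finite maps from $M(x-\rho)$ to $L(x-\rho)$ \cite[Kapitel 6]{Ja}. By (\ref{atone}), the multiplicity of $V(\lambda)$ in $U(\g)/J_x$ is therefore $K^\ell_{\lambda,0}(1)$. For $x=\rho/3$, $J_x$ is the kernel of the map from $U(\g)$ to the canonical filtered quantization of $\C[\cO]$, where $\cO=2A_2+A_1$ (see \cite{MM}, and also \cite{Pr}). This map is onto because $\bO$ is normal \cite{Som}. So $U(\g)/J_x\simeq\C[\bO]$ as $G$-modules.
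\end{proof}

\subsection{The function $H_0^\ell$ and the remaining questions}

When $\ell$ is orbital, Proposition \ref{zero} identifies $H_0^\ell$ with the graded character of $\C[\bO]$. This parallels the description of the cohomology of small quantum groups in \cite{BNPP}. In types $E_7$ and $E_8$, Lemma \ref{levi} leads to normality questions which we have not resolved. Our proof also gives no combinatorial rule for the differences in (\ref{conj}).

\begin{problem}
Decide (\ref{mono}) for $3\leq\ell\leq8$ in type $E_7$ and for $3\leq\ell\leq14$ in type $E_8$. In type $A$, find a combinatorial formula for the Schur coefficients of $H_\mu^{\ell+1}-H_\mu^\ell$.
\end{problem}

\end{document}
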